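\documentclass[10pt,a4paper]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\qedsymbol}{$\blacktriangle$}

\begin{document}

\title{\textbf{Tangent envelopes and Gauss maps\\ of complete minimal hypersurfaces:\\ sharp results in every dimension}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the tangent hyperplanes of a complete, non-flat minimal hypersurface of $\R^{m+1}$ cover the whole space, except possibly for a subset of an affine subspace of dimension $m-7$. The equators missed by the Gauss map obey an analogous bound. For $m\ge 7$ we also find the exponent which governs how fast the tangent hyperplanes approach an arbitrary point. The dimension bounds and the exponent are optimal, and we assume nothing about volume growth, curvature, properness, embeddedness or orientability. The main tool is a maximum principle which detects the critical dimension of stable minimal cones at a single point, without integral estimates or tangent cones.
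\end{abstract}

\section{Introduction}

How much of Euclidean space can the tangent hyperplanes of a complete minimal hypersurface leave uncovered? For surfaces in $\R^3$, Hasanis and Koutroufiotis \cite{HK} showed that only planes omit a point. In higher dimension, Bianchini, Mari and Rigoli \cite{BMR} used oscillation theory to prove that no point is omitted, and that the Gauss map meets every equator, even after a compact set is removed. They assume that the spherical mean of the scalar curvature is sufficiently negative compared with the volume growth. The link with spectral theory is that an omitted point or equator produces a positive Jacobi field, while their hypotheses force instability.

From dimension seven on there are non-flat stable hypersurfaces, and some of them do omit points. Thus instability cannot answer the question in general. In this paper we determine, in every dimension and with no additional hypotheses, the largest dimension that the omitted set can span.

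\subsection{The geometric setting}

Throughout, $\varphi:M^m\to\R^{m+1}$, $m\ge2$, is a connected, complete minimal immersion without boundary. We denote by $\nu$ a local unit normal, by $A$ the second fundamental form, and by $d$ the intrinsic distance from a fixed point. We regard $T_xM$ as an affine hyperplane through $\varphi(x)$, and set
$$
\mathcal O=\R^{m+1}\setminus\bigcup_{x\in M}T_xM,\qquad
\mathcal D=\{a\in\R^{m+1}:\langle a,\nu\rangle\neq0\text{ everywhere on }M\}.
$$
The unit vectors of $\mathcal D$ are the poles of the equators missed by the Gauss map. For $m\ge7$ we let
$$
\gamma_m=\frac{m-2}{2}-\sqrt{\frac{(m-2)^2}{4}-(m-1)}\ \in(1,2].
$$

\subsection{The two main results}

\begin{Theorem}\label{main}
Suppose that $M$ is not flat.
\begin{itemize}
\item[$(i)$] If $m\le6$, then $\mathcal O=\emptyset$. If $m\ge7$, then $\mathcal O$ is contained in an affine subspace of dimension $m-7$.
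\item[$(ii)$] If $m\le7$, then $\mathcal D=\emptyset$. If $m\ge8$, then $\mathcal D$ is contained in a linear subspace of dimension $m-7$.
\end{itemize}
Both bounds are attained.
\end{Theorem}

In particular, the union of the tangent hyperplanes is always dense. The second theorem makes this quantitative, and it also applies outside compact sets.

\begin{Theorem}\label{rate}
Let $m\ge7$ and let $\Omega\subset M$ be compact. Assume either that $\Omega=\emptyset$ and $M$ is not flat, or that $(1+|\varphi|)|A|$ is unbounded. Then, for every $p\in\R^{m+1}$ and every $\alpha<\gamma_m$,
$$
\inf\big\{\dist(p,T_xM):\ x\in M\setminus\Omega,\ |\varphi(x)|\le R\big\}=O(R^{-\alpha})\qquad\text{as }R\to+\infty .
$$
The statement is false for $\alpha>\gamma_m$.
\end{Theorem}

Part $(ii)$ of Theorem \ref{main} has a version at infinity as well.

\begin{Corollary}\label{infty}
Suppose that $d\,|A|$ is unbounded. Then the poles of those equators which the Gauss map does not meet along a divergent sequence span a subspace of dimension at most $\max\{m-7,0\}$.
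\end{Corollary}

\subsection{Earlier work and method}

We use the stable Bernstein theorem in the following form.

\begin{Theorem}\label{SB}
A connected, complete, two-sided, stable minimal immersion $M^n\to\R^{n+1}$ with $n\le6$ is a hyperplane.
\end{Theorem}

This is due to \cite{dCP,FCS,Po} for $n=2$, to \cite{CL,CLMS,Ma} for $n=3,4,5$ respectively, and to the recent preprint of Hong, Li and Wang \cite{HLW} for $n=6$. It immediately gives Theorem \ref{main} for $m\le6$, so our concern is the range $m\ge7$.

In arbitrary dimension, Alencar and Frensel \cite{AF} proved that $M$ is flat when $\mathcal O$ is open and non-empty. For entire minimal graphs, Theorem \ref{main}$(ii)$ is essentially the theorem of Farina \cite{Fa}, which refines one of Bombieri and Giusti \cite{BG}. The exponent $\gamma_m$ is known to govern the decay of positive Jacobi fields on area-minimizing hypersurfaces; see Simon \cite{Si} and Z.~Wang \cite{Wa}. These results on graphs and minimizers depend on area bounds, which are not available here.

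Our substitute is Theorem \ref{key}. Its starting point, the maximum principle for the quotient of $|A|$ by a positive Jacobi field, is classical; see Ecker and Huisken \cite{EH}. The new step is to add to $|A|^2$ a large multiple of the squared gradients of the Jacobi fields generated by the dilation and by certain translations. At a maximum point this forces $\nabla A$ to behave as it does on a cone. The improved Kato inequality on cones, which goes back to Simons \cite{Ss}, then becomes available at that point with its sharp constant.

Theorems \ref{rate} and \ref{key} do not use Theorem \ref{SB}. Neither does Theorem \ref{main}$(i)$ when $\varphi$ is proper (Remark \ref{proper}). We leave open whether $M$ must split isometrically along the affine hull of $\mathcal O$.

\section{Jacobi fields and a first maximum principle}

A Jacobi field is a solution of $\Delta v+|A|^2v=0$. The existence of a positive one implies stability \cite{FCS}. We use the convention $D_X\nu=-AX$, and write $x^T$ for the tangential part of the position vector. The functions $J_0=\langle\varphi,\nu\rangle$ and $J_a=\langle a,\nu\rangle$, $a\in\R^{m+1}\setminus\{0\}$, are Jacobi fields. By the Codazzi equation,
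\begin{equation}\label{hess}
\begin{array}{ll}
\nabla J_0=-Ax^T, &\quad \Hess J_0=-\nabla_{x^T}A-A-J_0A^2,\\[0.1cm]
\nabla J_a=-Aa^T, &\quad \Hess J_a=-\nabla_{a^T}A-J_aA^2 .
\end{array}
\end{equation}
Since $\mathrm{Ric}=-A^2$, every Jacobi field $J$ satisfies
\begin{equation}\label{bochner}
\Delta\nabla J=-|A|^2\nabla J-J\nabla|A|^2-A^2\nabla J .
\end{equation}
We also recall Simons' identity and the refined Kato inequality \cite{Ss,SSY}:
\begin{equation}\label{simons}
\Delta A=-|A|^2A,\qquad |\nabla A|^2\ge\Big(1+\frac2m\Big)|\nabla|A||^2 .
\end{equation}

Where $|A|$ is bounded, intrinsic balls of a uniform radius are graphs with uniform estimates. On such regions positive Jacobi fields satisfy the Harnack inequality and $|\nabla v|+|\Hess v|\le Cv$. We shall use the standard point-picking argument (see \cite{Wh}) in the following form.

\medskip
\noindent\textbf{Blow-up.} \emph{If $\rho_j|A|(x_j)\to+\infty$, there are points $y_j\in B_{\rho_j}(x_j)$ with $\kappa_j=|A|(y_j)\ge|A|(x_j)$ such that a subsequence of the immersions $\kappa_j(\varphi-\varphi(y_j))$ of $B_{\rho_j}(x_j)$, pointed at $y_j$, converges smoothly to a connected, complete, non-flat minimal immersion with bounded second fundamental form. Positive Jacobi fields on $B_{\rho_j}(x_j)$, normalized at $y_j$, subconverge to a positive Jacobi field on the limit.}
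\medskip

From now on $0<\varepsilon\le 1/(24m)$ and $G_\varepsilon(s)=s(1+s)^\varepsilon$. Note that
\begin{equation}\label{G}
\mu\, G_\varepsilon(s)\le G_\varepsilon(\mu s)\le\mu^{1+\varepsilon}G_\varepsilon(s)\qquad\text{for }\mu\ge1 .
\end{equation}

\begin{Lemma}\label{point}
Let $v>0$ be a Jacobi field, let $F$ be a vector of Jacobi fields with $|F|\le v$, and let $q,w$ be smooth positive functions. Set
$$
f=\frac Fv,\quad \theta=\frac v{1+v},\quad U=\nabla\log v,\quad Z=\nabla\log q,\quad W=\nabla\log w .
$$
At a local maximum of $\Psi=wq\,e^{|f|^2/4}/G_\varepsilon(v)$ we have $|U|\le|Z|+|W|+|\nabla f|$ and
\begin{equation}\label{mp}
\varepsilon\theta|A|^2+\frac18|\nabla f|^2+\Big(\frac{\Delta q}{q}+|A|^2\Big)+2\langle Z,W\rangle+\frac{\Delta w}{w}\le3\varepsilon|Z+W|^2 .
\end{equation}
If $q=|A|$ and $F=0$, then at that point
\begin{equation}\label{KO}
\varepsilon\theta|A|^2\le C_m\big(|W|^2+|\Delta w|/w\big).
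\end{equation}
\end{Lemma}

\begin{proof}
Put $\xi=\nabla|f|^2/4$ and $Y=Z+W$, so that $|\xi|\le|\nabla f|/2$. We have $\Delta f=-2\nabla_Uf$ and
$$
\nabla\log G_\varepsilon(v)=(1+\varepsilon\theta)U,\qquad
-\Delta\log G_\varepsilon(v)=(1+\varepsilon\theta)|A|^2+(1+\varepsilon\theta^2)|U|^2 .
$$
At the maximum, $(1+\varepsilon\theta)U=Y+\xi$, hence $|U|\le|Y|+|\xi|$. Moreover
$$
0\ge\Delta\log\Psi\ge\frac{\Delta q}q-|Z|^2+\frac{\Delta w}w-|W|^2+(1+\varepsilon\theta)|A|^2+\frac12|\nabla f|^2+|U-\xi|^2-|\xi|^2 .
$$
Now $|U-\xi|^2=|Y-\varepsilon\theta U|^2\ge(1-3\varepsilon)|Y|^2-\varepsilon|\xi|^2$ and $(1+\varepsilon)|\xi|^2\le\frac38|\nabla f|^2$. This gives \eqref{mp}. For $q=|A|$, \eqref{simons} yields $\Delta q/q+|A|^2\ge\frac2m|Z|^2$, and \eqref{KO} follows from Young's inequality.
\end{proof}

Since $\varphi$ need not be proper, maxima need not be attained. Suppose that $\Psi\ge0$ is continuous, $0<\sup\Psi<+\infty$, and $|A|$ is bounded on a uniform neighborhood of $\{\Psi>\frac12\sup\Psi\}$. For small $\eta>0$ choose $x_1$ with $\Psi(x_1)\ge(1-\eta^2)\sup\Psi$. On a graphical ball of fixed radius about $x_1$, the function $\Psi e^{-\eta|\varphi-\varphi(x_1)|^2}$ has an interior maximum, at which $\Psi\ge\Psi(x_1)$. We call this an \emph{almost maximum point}.

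Absorbing the exponential into $w$, we see that at such a point \eqref{mp} holds up to an error $C\eta(1+|Z|^2+|W|^2)$. The bound on $|U|$ and \eqref{KO} hold up to an error $C\eta$. The parameter $\eta$ is always chosen last.

\begin{Lemma}\label{liouville}
Let $v$ be a positive Jacobi field on $M$, and suppose that $\Psi=|A|/G_\varepsilon(v)$ is bounded. Assume that $v$ is bounded away from zero on $\{\Psi>\frac12\sup\Psi\}$, and that $|A|$ is bounded on the unit neighborhood of this set. Then $M$ is flat.
\end{Lemma}

\begin{proof}
Otherwise $\theta|A|^2$ has a positive lower bound on that set. But \eqref{KO} with $w\equiv1$ gives $\varepsilon\theta|A|^2\le C\eta$ at almost maximum points.
\end{proof}

\section{Where do the thresholds come from?}

We first check that the results are sharp. For $m\ge7$, let $\mathbf C\subset\R^{m+1}$ be the cone over the minimal product $\mathbb S^i\times\mathbb S^j$ with $i+j=m-1$ and $|i-j|\le1$. It is strictly stable and strictly area-minimizing \cite{HS,Lin}. By Hardt and Simon \cite{HS}, on either side of $\mathbf C$ there is a smooth complete minimal hypersurface $H^m$ with $\langle x,\nu\rangle>0$. At infinity it is a normal graph over $\mathbf C$ of a function asymptotic to a non-zero multiple of $|x|^{-\gamma_m}$. Thus $\dist(0,T_xH)$ is comparable to $|x|^{-\gamma_m}$, and the exponent in Theorem \ref{rate} cannot be increased.

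The product $H^7\times\R^{m-7}$ omits $\{0\}\times\R^{m-7}$. If $\Sigma^8\subset\R^9$ is the entire graph of Bombieri, De Giorgi and Giusti \cite{BDG}, then for $\Sigma\times\R^{m-8}$ the set $\mathcal D$ contains $e_9+\R^{m-8}$, which spans $m-7$ dimensions.

Next we introduce the operator that produces these thresholds in the proofs. Fix a linear subspace $V\subset\R^{m+1}$ of dimension $k$ and put $n=m-k$; in what follows $n\ge 6$. Write $x=x'+y$ with $x'\in V^\perp$ and $y\in V$, and set $r=|x'|$.

A \emph{weight} is a compactly supported Lipschitz function $w=w(r,y)\ge0$ which is independent of $r$ for $r\le r_0$, for some $r_0>0$, is smooth on $\{w>0\}$, and satisfies there
$$
|D^2w|\le Cw\,\Theta,\qquad\text{where}\quad\Theta=1+\frac{|Dw|^2}{w^2}.
$$
Note that $w^2\Theta$ is bounded. We say that $w$ is \emph{coercive up to radius} $\Lambda\in[r_0,+\infty]$ if, for some $c>0$,
\begin{equation}\label{coercive}
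\mathcal Lw:=w_{rr}+\frac{n-3}{r}w_r+\Delta_yw+\frac2{r^2}w\ \ge\ c\,w\,\Theta\qquad\text{on }\{w>0,\ 0<r\le\Lambda\}.
\end{equation}
For functions of $\tau=\log r$ alone, $r^2\mathcal Lw=w_{\tau\tau}+(n-4)w_\tau+2w$. This equation is oscillatory for $n=6$, while for $n\ge7$ it has the positive solution $r^{1-\gamma_n}$.

\begin{Lemma}\label{weights}
\begin{itemize}
\item[$(i)$] If $n=6$, there is a weight with $w(0)=1$ which is coercive up to radius $+\infty$.
\item[$(ii)$] Let $k=0$, $m\ge7$, $0<\beta<\gamma_m-1$ and $\Lambda\ge2$. There is a weight supported in $\{\frac12\le r\le2\Lambda\}$, coercive up to radius $\Lambda$, with $w\le r^{-\beta}$ everywhere and $w\ge\frac18$ for $1\le r\le2$.
\end{itemize}
\end{Lemma}

\begin{proof}
$(i)$ Let $\chi:\R\to[0,1]$ be smooth, equal to $0$ for $\tau\le0$ and to $1$ for $\tau\ge1$. The solution of
$$
b'=\tfrac12\chi(\tau)(b^2-2b+2),\qquad b=0\ \text{ for }\tau\le0,
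$$
blows up at a finite time $\tau_*$, near which $b=1+\cot\frac{\tau_*-\tau}2$. Set $\omega=\exp(-\int_0^\tau b)$ for $\tau<\tau_*$, and $\omega=0$ afterwards. Near $\tau_*$ this is a multiple of $e^{-\tau}\sin^2\frac{\tau_*-\tau}{2}$. We have
$$
\frac{r^2\mathcal L\omega}{\omega}=b^2-2b+2-b'\ge\frac{1+b^2}6,
\qquad\text{so}\qquad \frac{\mathcal L\omega}{\omega}\ge c\Big(1+\frac{\omega_r^2}{\omega^2}\Big).
$$
Let $\zeta=s_+^2$, where $s=1-|y|^2/\rho^2$. Then
$$
\frac{\Delta_y\zeta}{\zeta}-\frac{|D\zeta|^2}{4\zeta^2}=\frac{4(1-(k+1)s)}{\rho^2s^2}\ge-\frac{(k+1)^2}{\rho^2}.
$$
Hence $w=\omega\zeta$ satisfies \eqref{coercive} for $\rho$ large. The bound on $D^2w$ holds because both factors vanish exactly to second order.

$(ii)$ Put $z=1/(2r)$, $g=(1-z)_+^2$ and $w=r^{-\beta}g\,\psi(r/\Lambda)$. Here $\psi:[0,2)\to(0,1]$ is smooth, equals $1$ on $[0,1]$, equals $(2-t)^2$ for $t$ near $2$, and is extended by zero. For $r>\frac12$ we have $g_\tau\ge0$ and $g_{\tau\tau}=2z^2-g_\tau$. Therefore, for $\frac12<r\le\Lambda$,
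$$
r^{2+\beta}\mathcal Lw=2z^2+(m-5-2\beta)g_\tau+\big(\beta^2-(m-4)\beta+2\big)g .
$$
The last coefficient is positive, because $\gamma_m-1$ is the smaller root of that polynomial. Also $m-5-2\beta>0$, because $\beta<1$. So $\mathcal Lw$ has a positive lower bound, while $w\Theta$ is bounded. The other assertions are clear.
\end{proof}

\section{A weighted curvature estimate: the key result}

Let $a_1,\dots,a_k$ be an orthonormal basis of $V$, and let
$$
J=\big(J_0,J_{a_1},\dots,J_{a_k}\big).
$$
Functions on $\R^{m+1}$ are regarded as functions on $M$ by composition with $\varphi$.

\begin{Theorem}\label{key}
Let $w$ be a weight which is coercive up to radius $\Lambda$. For every sufficiently small $\varepsilon$ there are constants $\lambda_0,C_0$, depending only on $m,k,w,\Lambda,\varepsilon$, with the following property.

Let $\mathcal U$ be an open neighborhood of the support of $w$. Suppose that on $\varphi^{-1}(\mathcal U)$ there are a unit normal and a positive Jacobi field $v$ such that $|J|\le v$, and such that $|A|$ and $|A|/v$ are bounded. Let $\lambda$ be the least non-negative number for which $w|A|\le G_\varepsilon(\lambda v)$. If $\lambda\ge\lambda_0$, there is a point of $\varphi^{-1}(\mathcal U)$ at which
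\begin{equation}\label{concl}
r>\Lambda,\qquad w|A|\ge\tfrac12G_\varepsilon(\lambda v),\qquad\lambda v\le C_0 .
\end{equation}
In particular, if $\Lambda=+\infty$ then $w|A|\le G_\varepsilon(\lambda_0v)$.
\end{Theorem}

The constants do not depend on the assumed bounds for $|A|$ and $|A|/v$.

\begin{proof}
Replace $v$ by $\lambda v$ and set $\delta=1/\lambda$. By \eqref{G},
$$
|J|\le\delta v,\qquad \sup\Psi_\varepsilon=1,\qquad\text{where }\Psi_\varepsilon=\frac{w|A|}{G_\varepsilon(v)} .
$$
For a constant $K\ge1$ define
$$
T=\big(A,\sqrt K\,\nabla J\big),\qquad q=|T|,\qquad f=\frac J{\delta v},\qquad\Psi=\frac{wq\,e^{|f|^2/4}}{G_\varepsilon(v)} .
$$
We shall take $K$ large and $\varepsilon$ small, and then $\delta$ small. The letter $C$ denotes constants depending only on $m,k,w$. The letter $\vartheta$ denotes quantities which tend to zero with $\delta$ when $K$ and $\varepsilon$ are fixed, uniformly with respect to $\varphi$ and $v$. We take $\eta\le\delta$, so the errors due to almost maximum points are absorbed in the terms containing $\vartheta$.

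\medskip
\emph{Step 1: $v$ is bounded where $\Psi$ is large.}
The function $\Psi_{\varepsilon/2}=(1+v)^{\varepsilon/2}\Psi_\varepsilon$ is bounded, and its supremum is at least $1$. At one of its almost maximum points we have $|A|\ge v/(2w)$, so \eqref{KO} gives $\varepsilon\theta v^2\le Cw^2\Theta\le C$. Thus $v$ is bounded there in terms of $\varepsilon$. Since $\Psi_\varepsilon\le1$, it follows that $\sup\Psi_{\varepsilon/2}\le C_\varepsilon$.

By \eqref{hess}, $q\le C\sqrt K|A|$ on the support of $w$. Therefore
$$
\Psi_\varepsilon\le\Psi\le C\sqrt K\,C_\varepsilon(1+v)^{-\varepsilon/2}.
$$
From now on we work at an almost maximum point of $\Psi$. There $\Psi\ge\frac9{10}$, and hence
\begin{equation}\label{vbound}
v\le C_0(K,\varepsilon),\qquad v\le Cwq .
\end{equation}

\emph{Step 2: bounds on the derivatives.}
We use the notation of Lemma \ref{point}, and set
$$
P=\frac{|\nabla T|}q,\qquad\Gamma=P^2-|Z|^2\ge0,\qquad E=P^2+\theta|A|^2+|\nabla f|^2+\Theta .
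$$
We have $|U|^2\le CE$, $J=\delta vf$ and $\nabla J=\delta v(\nabla f+f\otimes U)$. So \eqref{vbound} gives
\begin{equation}\label{small}
K|J|^2|A|^2\le\vartheta E,\qquad K|\nabla J|^2\le\vartheta E,\qquad\frac{K|\nabla J|^2}{q^2}\le\vartheta w^2E .
\end{equation}
By \eqref{bochner} and \eqref{simons},
$$
\frac{\Delta q}q+|A|^2\ge\Gamma-2\sqrt K|J||A|P-K|\nabla J|^2\ge\Gamma-\vartheta E .
$$
Thus \eqref{mp} becomes
\begin{equation}\label{master}
\varepsilon\theta|A|^2+\frac18|\nabla f|^2+\Gamma+2\langle Z,W\rangle+\frac{\Delta w}w\le6\varepsilon(P^2+\Theta)+\vartheta E .
\end{equation}

We need a refined Kato inequality for $T$. Let $\kappa^2=1-1/m$. By \eqref{simons}, $|\nabla|A||\le\kappa|\nabla A|$. A symmetric matrix $Q$ satisfies $|Qe|\le\kappa|Q|+|\operatorname{tr}Q|/m$ for every unit vector $e$. We apply this to the Hessians of the components of $J$, using $\Delta J=-|A|^2J$. The Cauchy--Schwarz inequality then gives
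$$
|Z|\le\kappa P+\sqrt K|J||A|,\qquad\text{hence}\qquad\Gamma\ge\frac{P^2}m-\vartheta E .
$$
By minimality, $|\Delta w|\le Cw\Theta$. Since $6\varepsilon\le1/(4m)$, inequality \eqref{master} and Young's inequality show that, for $\delta$ small,
\begin{equation}\label{apriori}
P^2+|\nabla f|^2+\varepsilon\theta|A|^2\le C\Theta .
\end{equation}
It is essential that this constant does not depend on $K$.

\medskip
\emph{Step 3: the point behaves like a point of a cone.}
We write $o(1)$ for quantities which can be made arbitrarily small by taking $K$ large and $\varepsilon$ small, and then $\delta$ small. We abbreviate $o(1)\sqrt\Theta$ and $o(1)\Theta$ by $o(\sqrt\Theta)$ and $o(\Theta)$. From \eqref{vbound}, \eqref{small}, \eqref{apriori} and $K|\Hess J|^2\le q^2P^2$ we obtain $q=(1+o(1))|A|$ and
$$
|J|=o(1),\qquad |J||A|=o(\sqrt\Theta),\qquad\frac{|\nabla J|}{|A|}=o(1),\qquad\frac{|\Hess J|}{|A|}=o(\sqrt\Theta).
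$$
In particular $\Psi_\varepsilon\ge\frac9{10}e^{-1/4}-o(1)\ge\frac12$. Together with \eqref{vbound}, this proves the last two assertions in \eqref{concl}.

Let $\widehat A=A/|A|$. Since $\sqrt K|\nabla J|=o(1)q$ and $P\le C\sqrt\Theta$, differentiating $q^2$ gives $Z=\nabla\log|A|+o(\sqrt\Theta)$. Hence
\begin{equation}\label{Gamma}
\Gamma\ge\frac{|\nabla A|^2}{q^2}-|Z|^2=|\nabla\widehat A|^2+o(\Theta).
\end{equation}
Let $X=(x')^T=x^T-\sum_iy_ia_i^T$. As $y$ is bounded on the support of $w$, \eqref{hess} gives
\begin{equation}\label{cone}
\widehat AX=o(1),\qquad\frac{\nabla_XA}{|A|}=-\widehat A+o(\sqrt\Theta),\qquad\frac{\nabla_{a_i^T}A}{|A|}=o(\sqrt\Theta).
\end{equation}
Consequently $\langle Z,X\rangle=-1+o(\sqrt\Theta)$ and $\langle Z,a_i^T\rangle=o(\sqrt\Theta)$. Since $w_r=0$ for $r\le r_0$, we conclude that
\begin{equation}\label{ZW}
\langle Z,W\rangle=-\frac{w_r}{rw}+o(\Theta).
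\end{equation}

Next, $\Delta w=\operatorname{tr}D^2w-D^2w(\nu,\nu)$. Both $\langle x',\nu\rangle$ and the projection of $\nu$ onto $V$ are $o(1)$, so $D^2w(\nu,\nu)=w_r/r+o(\Theta)w$. As $\dim V^\perp=n+1$,
\begin{equation}\label{lapw}
\Delta w=w_{rr}+\frac{n-1}rw_r+\Delta_yw+o(\Theta)w .
\end{equation}

\emph{Step 4: conclusion.}
Let $\{e_i\}$ be an orthonormal tangent frame and set $Q_i=\nabla_{e_i}\widehat A$. The Codazzi equation gives $(\nabla_{e_i}A)X=(\nabla_XA)e_i$. By \eqref{cone}, therefore, $Q_iX=-\widehat Ae_i+o(\sqrt\Theta)$, and so
$$
\sum_i|Q_iX|^2=1+o(\Theta),\qquad\langle Q_iX,X\rangle=o(\sqrt\Theta).
$$
A symmetric matrix $Q$ satisfies $|Q|^2\ge2|Qe|^2-\langle Qe,e\rangle^2$ for every unit vector $e$. If $r\ge r_0/2$, then $|X|=r+o(1)$, and taking $e=X/|X|$ we get
$$
|\nabla\widehat A|^2\ge\frac2{r^2}+o(\Theta).
$$
If $r<r_0/2$, then $|X|\le r_0/2$, which gives directly $|\nabla\widehat A|^2\ge2/r_0^2+o(\Theta)$.

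Suppose that $r\le\Lambda$. We combine these bounds with \eqref{Gamma}, \eqref{ZW}, \eqref{lapw} and \eqref{coercive}; in the case $r<r_0/2$ we apply \eqref{coercive} at $(r_0,y)$. The result is
$$
\Gamma+2\langle Z,W\rangle+\frac{\Delta w}w\ge c\,\Theta+o(\Theta).
$$
By \eqref{master} and \eqref{apriori}, the left-hand side is at most $o(\Theta)$. This contradiction shows that $r>\Lambda$.
\end{proof}

\section{Geometric applications}

We write $\nu^V$ for the projection of $\nu$ onto $V$. Wherever $\langle\varphi-p,\nu\rangle$ or $\langle a,\nu\rangle$ does not vanish, its sign selects a unit normal. Thus two-sidedness is automatic in the proofs below.

\subsection{The Gauss map: proof of Theorem \ref{main}$(ii)$ and Corollary \ref{infty}}

The next proposition is also needed for tangent envelopes. Its second step adapts the continuation argument for multigraphs of Hauswirth, Rosenberg and Spruck \cite{HRS}. Its last step recovers the result of \cite{Fa} by dimension reduction.

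\begin{Proposition}\label{multi}
Let $M$ be two-sided and stable, with $|A|$ bounded. Suppose that $|\nu^V|\le\langle e,\nu\rangle$ for some $e\in\R^{m+1}$ and some subspace $V$ with $\dim V\ge m-6$. Then $M$ is flat.
\end{Proposition}

\begin{proof}
Let $u=\langle e,\nu\rangle$. If $u\equiv0$, then $V$ is everywhere tangent, so $M=M'\times V$. The factor $M'$ is complete and stable, and has dimension at most six. Hence $M$ is flat by Theorem \ref{SB}.

By the strong maximum principle we may thus assume $u>0$. We call $e$ vertical, and let $\pi:M\to e^\perp=\R^m$ be the vertical projection, which is a local diffeomorphism.

\medskip
\emph{Step 1.} Let $u(x_j)\to0$. By the Harnack inequality, every pointed limit of the translates $\varphi-\varphi(x_j)$ has $u\equiv0$ and carries a positive Jacobi field. By the case just treated, it is a vertical hyperplane.

\medskip
\emph{Step 2: $M$ is a graph over a convex domain.}
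Let $\varrho(x)$ be the radius of the largest ball about $\pi(x)$ on which $\pi$ has a local inverse through $x$. If $\varrho(x)=+\infty$ for some $x$, then $M$ is an entire graph. Otherwise $\varrho$ is finite and continuous. Since $|A|$ is bounded, $\varrho(x_j)\to0$ implies $u(x_j)\to0$.

Fix $x$, and let $B$ be its maximal ball. There is $z\in\partial B$ such that $\varrho\to0$ at the lifts of points of $B$ tending to $z$. Indeed, otherwise the inverse would extend across every boundary point, and hence to a larger ball. Choose coordinates $(x_1,x'')$ in which $z=0$ and $B$ is tangent to $\Pi=\{x_1=0\}$ from the side $x_1<0$. Let $\sigma$ be the lift of the radius ending at $z$.

By Step 1, the limits of $M$ along $\sigma$ under vertical translations are hyperplanes $\Pi'\times\R$ with $z\in\Pi'$. We claim that $\Pi'=\Pi$. If not, $\Pi'$ contains a short segment which enters $B$ transversally at $z$. It is the $C^1$ limit of projections of curves in $M$ starting on $\sigma$, along which $u\to0$. These projections stay in $B$, so the curves lie on the graph over $B$. Their endpoints project into a compact subset of $B$, over which $u$ has a positive lower bound. This is a contradiction.

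Thus $\nu\to\pm\partial_{x_1}$ along $\sigma$, and the height $t$ is eventually strictly monotone along $\sigma$. By completeness it diverges, say to $+\infty$. Near the points of $\sigma$ of large height, $M$ is a graph over a disc of radius $2$ in $\Pi\times\R$. These graphs agree on overlaps, and yield a piece
$$
x_1=g(x'',t),\qquad|x''|<1,\quad t\ge t_1,
$$
with $g\to0$ uniformly as $t\to+\infty$. Since $u>0$, the derivative $g_t$ never vanishes. It is positive along $\sigma$, hence everywhere.

So $\pi$ has an inverse on a half-ball $B^-\subset\{x_1<0\}$ centered at $z$, and this inverse diverges along the flat face. It agrees with the inverse on $B$, since $B\cap B^-$ is convex and both lifts contain the end of $\sigma$. For $\tilde x$ near $x$, the perpendicular segment from $\pi(\tilde x)$ to $\Pi$ lies in $B\cup B^-$, except for its endpoint, and its lift diverges. Therefore
$$
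\varrho(\tilde x)\le\dist(\pi(\tilde x),\Pi),\qquad\text{with equality at }\tilde x=x .
$$

Thus $\varrho$ is locally supported from above by an affine function at every point, and so it is concave along lifted segments. On such a segment $\varrho$ is at least the smaller of its values at the endpoints. It follows that the set of points joined to a given point by a lifted segment is closed. It is also open, so it is all of $M$. Hence $\pi$ is injective and $\pi(M)$ is convex.

\medskip
\emph{Step 3.} Extended vertically, $\nu$ is a divergence-free unit field on $\pi(M)\times\R$. Let $\mathcal K$ be a convex body in this set which is contained in a ball $B_R$ of $\R^{m+1}$. The divergence theorem gives
$$
\mathrm{Vol}(M\cap\mathcal K)\le\mathrm{Vol}(\partial\mathcal K)\le\mathrm{Vol}(\partial B_R).
$$
Intrinsic unit balls have a uniform lower volume bound, so $M$ is properly embedded. It is area-minimizing: it is calibrated in $\pi(M)\times\R$, and the nearest point projection onto a convex set does not increase the area of a competitor.

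We now use the standard theory of minimizing boundaries \cite{Gi}. If $M$ is not flat, its tangent cones at infinity are singular. Dimension reduction produces from them a minimizing cone $\mathbf C\times\R^{j}$, where $\mathbf C$ is singular exactly at its vertex. By \cite{Ss}, $\dim\mathbf C\ge7$. Convergence is smooth at regular points, so $|\nu^V|\le\langle e,\nu\rangle$ still holds on the regular part of this cone.

The link of $\mathbf C$ is closed, connected and not totally geodesic. On it $\Delta\langle e,\nu\rangle=-|A|^2\langle e,\nu\rangle$. Integration and the strong maximum principle give $\langle e,\nu\rangle\equiv0$. So $\nu^V\equiv0$, and the cone is invariant under translations in $V$. This forces $V\subset\R^j$, whence $\dim\mathbf C\le6$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}$(ii)$]
Suppose that $\mathcal D\ne\emptyset$ spans a subspace $V$ with $\dim V\ge m-6$. Choose a basis $b_i\in\mathcal D$ of $V$ with $\langle b_i,\nu\rangle>0$. Then $|\nu^V|\le\langle e,\nu\rangle$, where $e$ is a large multiple of $\sum_ib_i$.

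Apply the blow-up with $\rho_j=j$ at a fixed point where $A\neq0$. The limit is non-flat and stable, has bounded $|A|$, and satisfies the same inequality. This contradicts Proposition \ref{multi}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{infty}]
If the conclusion fails, there are $\max\{m-6,1\}$ independent vectors $b_i$ with $\langle b_i,\nu\rangle\ne0$ outside a compact set. Choose $x_j$ with $d(x_j)|A|(x_j)\to+\infty$, and set $\rho_j=d(x_j)/2$. The balls $B_{\rho_j}(x_j)$ eventually avoid that compact set. After passing to a subsequence and changing the signs of the $b_i$, we have $\langle b_i,\nu\rangle>0$ on these balls. The blow-up contradicts Proposition \ref{multi} as before.
\end{proof}

\subsection{Tangent envelopes: proof of Theorem \ref{main}$(i)$}

We first verify the qualitative hypotheses of Theorem \ref{key}.

\begin{Lemma}\label{local}
Suppose that $u=\langle\varphi,\nu\rangle>0$ and $|\nu^V|\le Cu$ on $M$, where $\dim V\ge m-6$. Then $|A|$ and $|A|/u$ are bounded on $\{|\varphi|\le R\}$, for every $R$.
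\end{Lemma}

\begin{proof}
Suppose that $|A|(x_j)\to+\infty$ with $|\varphi(x_j)|\le R$. We blow up with $\rho_j=1$, and may assume that $\varphi(y_j)\to e$. Since $\kappa_j\to+\infty$, the unscaled function $u$ converges to $\langle e,\nu\rangle$. So the limit is stable and satisfies $|\nu^V|\le C\langle e,\nu\rangle$. This contradicts Proposition \ref{multi}, and proves the first bound.

For the second, it suffices to bound $|A|/u$ along a subsequence of any sequence $x_j$ with $|\varphi(x_j)|\le R$ and $u(x_j)\to0$. Let $\sigma(s)$, $s\ge0$, be an integral curve of $-x^T$. Along it $|\varphi|$ does not increase, so $|A|$ is bounded. By \eqref{hess},
$$
\nabla_{\sigma'}(e^{-s}A)=e^{-s}(\Hess u+uA^2).
$$
Integrating,
\begin{equation}\label{flow}
|A|(\sigma(0))\le\sup_\sigma\big(|\Hess u|+u|A|^2\big).
\end{equation}

By the first bound, a subsequence of the immersions $\varphi$ pointed at $x_j$ converges smoothly to a complete immersion. It has $u\equiv0$ by the Harnack inequality. Applying \eqref{flow} to this limit, we see that it is a hyperplane.

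Hence, for $j$ large, $|\varphi|>R$ on the boundary of $B_{2R+2}(x_j)$, and the curve $\sigma$ starting at $x_j$ never leaves this ball. On the ball $u+|\Hess u|\le C_Ru(x_j)$. So \eqref{flow} gives $|A|(x_j)\le C_Ru(x_j)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}$(i)$]
For $m\le6$ the claim follows from Theorem \ref{SB}. Let $m\ge7$, and suppose that $\mathcal O$ contains affinely independent points $p_0,\dots,p_k$, with $k=m-6$.

Choose signs $s_i$ so that $u_i=s_i\langle\varphi-p_i,\nu\rangle>0$, and numbers $t_i>0$ with $|\sum_it_is_i|=1$. After a translation, and possibly reversing $\nu$, we have
$$
u:=\sum_it_iu_i=\langle\varphi,\nu\rangle>0 .
$$
Let $V$ be spanned by the vectors $p_i-p_0$. Since $|\langle p_i-p_0,\nu\rangle|\le u_0+u_i$, we have $|\nu^V|\le Cu$. So Lemma \ref{local} applies.

Here $n=6$. Let $w$ be the weight of Lemma \ref{weights}$(i)$, and fix $\varepsilon$ as in Theorem \ref{key}. For $L\ge1$ consider the immersion $\varphi/L$, with the positive Jacobi field $v=(1+C)u$, which we do not rescale. For this immersion $|J|\le u/L+Cu\le v$, and the norm of the second fundamental form is $L|A|$. Theorem \ref{key} gives
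$$
w\big(\varphi(x)/L\big)\,L\,|A|(x)\le G_\varepsilon\big(\lambda_0v(x)\big)\qquad\text{for all }x\in M,\ L\ge1 .
$$
Letting $L\to+\infty$ with $x$ fixed, we obtain $A\equiv0$, contrary to the hypothesis.
\end{proof}

\begin{Remark}\label{proper}
\emph{If $\varphi$ is proper, the conclusion of Lemma \ref{local} holds by compactness. The last paragraph then uses only the maximum principle. It also covers $m=6$, with $V=\{0\}$, and $m<6$, after taking the product with $\R^{6-m}$.}
\end{Remark}

\subsection{The rate of approach: proof of Theorem \ref{rate}}

\begin{proof}
We may assume $p=0$ and $\alpha>1$. Let $\ell(R)$ be the infimum in the statement. If $\ell(R)=0$ for some $R$, there is nothing to prove. Otherwise we can orient $M\setminus\Omega$ so that $u=\langle\varphi,\nu\rangle>0$, and
$$
\ell(R)\le u\le R\qquad\text{on }\{|\varphi|\le R\}\setminus\Omega .
$$

The function $|A|$ is bounded on each set $\{|\varphi|\le R\}$. Indeed, a sequence in this set with $|A|(x_j)\to+\infty$ diverges in $M$, so the balls $B_1(x_j)$ eventually avoid $\Omega$. Its blow-up would be non-flat, with bounded $|A|$, and would carry a Jacobi field lying between two positive constants. This contradicts Lemma \ref{liouville}.

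Next we claim that
\begin{equation}\label{start}
\frac{|\varphi|^2|A|}u\to+\infty\quad\text{along some sequence with }|\varphi|\to+\infty .
\end{equation}
If $(1+|\varphi|)|A|$ is unbounded, this follows from $u\le|\varphi|$. Suppose instead that $\Omega=\emptyset$ and that \eqref{start} fails. Then $|A|/G_\varepsilon(u)\le C(1+|\varphi|)^{-2}$, so the positive superlevel sets of this function have bounded image. By Lemma \ref{liouville}, $M$ is flat, which is excluded.

Fix $\beta\in(\alpha-1,\gamma_m-1)$, and $\Lambda\ge2$ with $\Lambda^{1+\beta-\alpha}>16$. Let $w$ be the weight of Lemma \ref{weights}$(ii)$. Choose $\varepsilon$ so small that Theorem \ref{key} applies and
\begin{equation}\label{choice}
\frac18\Big(\frac{\Lambda^{1+\beta}}2\Big)^{1/(1+\varepsilon)}\ge\Lambda^\alpha .
\end{equation}
For a point $x$ with $L\le|\varphi(x)|\le2L$, define $\mu(x,L)$ by
$$
L|A|(x)=G_\varepsilon\big(\mu(x,L)\,u(x)/L\big).
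$$
Since $u/L\le2$, \eqref{G} gives $L^2|A|/u\le3\max\{1,\mu\}^{1+\varepsilon}$. By \eqref{start} we can therefore choose $x_0$ and $L_0$ such that $\mu(x_0,L_0)\ge8\lambda_0$ and $|\varphi|<L_0/4$ on $\Omega$. Set $L_j=\Lambda^jL_0$.

Suppose that $x_j$ has been found, with $L_j\le|\varphi(x_j)|\le2L_j$ and $\mu_j=\mu(x_j,L_j)\ge8\lambda_0$. We apply Theorem \ref{key} to $\varphi/L_j$, with $V=\{0\}$, $v=u/L_j$ and $\mathcal U=\{\frac14<r<3\Lambda\}$. Since $w\ge\frac18$ at $\varphi(x_j)/L_j$, \eqref{G} gives $\lambda\ge\mu_j/8\ge\lambda_0$. We obtain a point $x_{j+1}$ with $L_{j+1}<|\varphi(x_{j+1})|\le2L_{j+1}$, at which
$$
L_j|A|\ge\frac{\Lambda^\beta}2\,G_\varepsilon\Big(\frac{\lambda u}{L_j}\Big),\qquad u\le\frac{8C_0L_j}{\mu_j}.
$$
Multiplying the first inequality by $\Lambda$ and using \eqref{G} and \eqref{choice},
$$
\mu_{j+1}\ge\Big(\frac{\Lambda^{1+\beta}}2\Big)^{1/(1+\varepsilon)}\Lambda\lambda\ge\Lambda^{1+\alpha}\mu_j .
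$$
So the construction continues for all $j$, and $\mu_j\ge\mu_0(L_j/L_0)^{1+\alpha}$. The second inequality now yields
$$
\ell(2L_{j+1})\le u(x_{j+1})\le CL_j^{-\alpha}.
$$
As $\ell$ is non-increasing, $\ell(R)=O(R^{-\alpha})$. Sharpness was shown in Section 3.
\end{proof}

\end{document}
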